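\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\rm (\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Assumption}
\newcommand{\Law}{{\rm Law}}
\newcommand{\one}{{\bf 1}}
\allowdisplaybreaks

\begin{document}

\title{Berry-Esseen bounds for Brownian motion on negatively curved manifolds without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Brownian motion on a complete Gromov hyperbolic manifold with Ricci curvature bounded below and positive bottom of the spectrum. This covers every Cartan-Hadamard manifold of pinched negative curvature, and no symmetry or convergence at infinity is assumed. We prove that the heat kernel divided by the Green function is asymptotically a Gaussian density in time, and obtain its exact asymptotics in the ballistic range. From this we derive Berry-Esseen bounds of the optimal order $t^{-1/2}$ for the position of the Brownian motion, in total variation, and for its radial part. On the universal cover of a closed negatively curved manifold we prove that Ledrappier's central limit theorem for the distance holds in total variation with the same optimal rate. The main step in the general case is a uniform zero-free region for the Green function as a function of the spectral parameter.
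\end{abstract}

\section{Introduction}

Let $M$ be a complete Riemannian manifold of dimension $n\ge2$, and let $X_t$ be the Brownian motion generated by $\frac12\Delta$ and started at $o\in M$. If $M$ is a Cartan-Hadamard manifold and $r=d(o,\cdot)$, the radial part $R_t=r(X_t)$ satisfies
\begin{equation}\label{eq:radial}
dR_t=dB_t+\tfrac12\Delta r(X_t)\,dt .
\end{equation}
On the hyperbolic space $\mathbb H^n$ the drift is a function of $R_t$ with a positive limit at infinity. There Shiozawa \cite{Shi23} proved a Berry-Esseen bound of order $t^{-1/2}$, and showed that it is sharp for $n=2$ and for odd $n$. Kusuoka and Shiozawa \cite{KS24} obtained the same rate in total variation for a class of one-dimensional diffusions whose coefficients converge at infinity. The question that motivates \cite{Shi23} is how the geometry and the spectrum of the space determine such long-time behaviour.

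Without rotational symmetry \eqref{eq:radial} is not a closed equation, and its drift need not converge. Ledrappier \cite{Led95} proved a central limit theorem for $R_t$ when $M$ is the universal cover of a closed negatively curved manifold, and Kim \cite{Kim20} extended it to quotients of finite volume. Both proofs rest on the ergodic theory of the quotient. We know of no rate in these theorems outside the locally symmetric case, and of no central limit theorem valid on all Cartan-Hadamard manifolds of pinched negative curvature. On such a manifold even $R_t/t$ may fail to converge.

We show that Gaussian fluctuations, with the optimal rate, are nevertheless always present. We assume only that $M$ is Gromov hyperbolic, has Ricci curvature bounded below, and has positive bottom of the spectrum. Let $p_t$ be the heat kernel and $G(w)=\int_0^\infty p_t(o,w)\,dt$. Then $t\mapsto p_t(o,w)/G(w)$ is a probability density, that of the travel time from $o$ to $w$. Let $m(w)$ and $v(w)$ be its mean and variance. Both turn out to be comparable to $d(o,w)$ outside a fixed ball $B(o,d_0)$. Write $\varphi_v$ for the centered normal density with variance $v$, and $\Phi$ for the standard normal distribution function. Theorem \ref{thm:BE} states that for $t\ge1$
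\begin{gather}
\int_M\Big|p_t(o,w)-G(w)\,\varphi_{v(w)}\big(t-m(w)\big)\one_{\{d(o,w)\ge d_0\}}\Big|\,dw\le\frac C{\sqrt t},\label{eq:intro1}\\
\sup_{a\in\mathbb R}\bigg|P\bigg(\frac{m(X_t)-t}{\sqrt{v(X_t)}}\le a\bigg)-\Phi(a)\bigg|\le\frac C{\sqrt t}.\label{eq:intro2}
\end{gather}
It also determines the law of $R_t$ to the same precision. If $\gamma$ is a geodesic ray from $o$ to a boundary point $\xi$, then
\begin{equation}\label{eq:intro3}
\sup_{r\ge d_0}\bigg|P\big(R_t\le r\,\big|\,X_\infty=\xi\big)-\Phi\bigg(\frac{m(\gamma(r))-t}{\sqrt{v(\gamma(r))}}\bigg)\bigg|\le\frac C{\sqrt t}.
\end{equation}
These bounds come from a pointwise description of the heat kernel, Theorem \ref{thm:HK}. It includes a saddle point formula for $p_t(x,y)$ with relative error $O(1/d(x,y))$.

In this generality the law of $R_t$ need not be close to a normal law in total variation (see Section \ref{sec:sharp}). We prove that it is close when $M$ is the universal cover of a closed negatively curved manifold. With Ledrappier's constants $\ell,\sigma>0$ and a standard normal variable $Z$, Theorem \ref{thm:cocompact} gives
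\begin{equation}\label{eq:intro4}
d_{\rm TV}\bigg(\Law\bigg(\frac{R_t-\ell t}{\sigma\sqrt t}\bigg),\Law(Z)\bigg)\le\frac C{\sqrt t},\qquad t\ge1 .
\end{equation}
This is the bound of \cite{KS24}, now in variable curvature. The rate in \eqref{eq:intro1}--\eqref{eq:intro4} cannot be improved.

Sharp heat kernel bounds in negative curvature are known in the presence of additional structure, for example on hyperbolic spaces \cite{DM88} and on a class of asymptotically hyperbolic manifolds \cite{CH20}. Ledrappier and Lim \cite{LL21} found the asymptotics of $p_t(x,y)$ for fixed $x,y$ on universal covers of closed negatively curved manifolds. That regime lies at the bottom of the spectrum and is not covered here. The closest precedents for Theorem \ref{thm:HK} are Lalley's saddle point approximation on homogeneous trees \cite{Lal91}, and the local limit theorems for ballistic walks in a fixed environment on a line or a strip \cite{LS11,DG19}. The idea of measuring position by mean passage time comes from the latter subject.

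Our method is as follows. The Laplace transform of the travel time is a ratio of Green functions $G_\lambda(x,y)$. We prove that it has no zeros in a complex disc whose radius does not depend on $x$ and $y$. Its logarithm should solve a Riccati equation, which we solve by a contraction argument among Lipschitz functions. The input is a uniform gradient bound for the Poisson equation of the conditioned process. This bound plays the part of the Stein factor in \cite{KS24}, and it follows from Ancona's inequalities \cite{Anc87,Anc90}. That a zero-free disc yields a central limit theorem is a known principle \cite{Bry93}. To get a local theorem we also need decay along vertical lines, which we deduce from the Li-Yau inequality. For \eqref{eq:intro4} we combine Ledrappier's contraction property with the spectral method \cite{HH01} and a cancellation argument in the style of Dolgopyat \cite{Dol98}.

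Section \ref{sec:prelim} collects estimates of Green functions. Section \ref{sec:HK} treats the heat kernel. Sections \ref{sec:BE} and \ref{sec:cocompact} contain the Berry-Esseen bounds in the general case and in the case of a compact quotient. Since we make no assumption on the injectivity radius, the Appendix proves Ancona's inequalities in the form that we use.

\subsection*{Notations}

We write $dw$ for the Riemannian measure, $V(x)$ for the volume of $B(x,1)$, and $P_x,E_x$ for the law and expectation of Brownian motion started at $x$, with $P=P_o$ and $E=E_o$. The Gromov product is $(y|w)_x=\frac12(d(x,y)+d(x,w)-d(y,w))$. We set $d_{\rm TV}(\mu,\nu)=\sup_A|\mu(A)-\nu(A)|$. The letters $c,C$ stand for positive constants whose values may change, and $f\asymp f'$ means $cf\le f'\le Cf$.

\section{Preliminary}\label{sec:prelim}

The following is assumed throughout.

\begin{ass}\label{ass}
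$M$ is a complete connected Riemannian manifold of dimension $n\ge2$ such that
\begin{itemize}
\item ${\rm Ric}\ge-\kappa$ for some $\kappa\ge0$;
\item for some $\delta>0$, each side of every geodesic triangle lies within distance $\delta$ of the union of the other two;
\item the bottom $\lambda_0$ of the $L^2$-spectrum of $-\frac12\Delta$ is positive.
\end{itemize}
\end{ass}

Every Cartan-Hadamard manifold with sectional curvature between two negative constants satisfies this. So does every metric with Ricci curvature bounded below that is bi-Lipschitz to such a metric.

Fix a compact interval $I\subset(-\infty,\lambda_0)$. Outside Section \ref{sec:cocompact}, constants depend only on $n,\kappa,\delta,\lambda_0$ and $I$. For ${\rm Re}\,\lambda<\lambda_0$ put
\[
G_\lambda(x,y)=\int_0^\infty e^{\lambda t}p_t(x,y)\,dt,\qquad H_\lambda(x,y)=\int_1^\infty e^{\lambda t}p_t(x,y)\,dt .
\]
The kernel $H_\lambda$ is a smooth substitute for $G_\lambda$. When $\lambda\in I$ is fixed we drop the subscript, use $G$ also for the integral operator, and write
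\[
\psi_y=e^\lambda p_1(\cdot,y),\qquad g(x,y)=\sqrt{V(x)V(y)}\,H(x,y).
\]
Thus $H(\cdot,y)=G\psi_y$ and $(\frac12\Delta+\lambda)H(\cdot,y)=-\psi_y$.

\subsection{Estimates of heat kernels and Green functions}

We recall some consequences of the Ricci bound. Let $d=d(x,y)$. Volume comparison and the results of Li and Yau \cite{LY86} give
\begin{gather}
V(y)\le Ce^{Cd}V(x),\qquad {\rm vol}\,B(x,r)\le Ce^{Cr}V(x),\label{eq:vol}\\
p_t(x,y)\le\frac{Ce^{-cd^2/t}}{t^{n/2}V(x)}\quad(t\le1),\qquad p_t(x,y)\ge\frac{ce^{-C(t+d^2/t)}}{V(x)}\quad(t\ge1),\label{eq:gauss}\\
p_t(x',y)\le Cp_s(x,y)\qquad(t\ge1,\ 1\le s-t\le2,\ d(x,x')\le1).\label{eq:harnack}
\end{gather}
We also use the local form of their gradient estimate. If $u>0$ solves $\partial_tu=\frac12\Delta u$ on $\mathbb R\times B(x,1)$, then
\begin{equation}\label{eq:LY}
\frac{|\nabla u|^2}{u^2}-4\,\frac{\partial_tu}u\le C\quad\text{on }\mathbb R\times\{x\}.
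\end{equation}
Applied to $e^{-\lambda t}f$, this gives the elliptic Harnack inequality for nonnegative solutions of $(\frac12\Delta+\lambda)f=0$. By \cite{CTT18}, every $C^2$ function $u$ satisfies
\begin{equation}\label{eq:CTT}
|\nabla u(x)|\le C\sup_{B(x,1)}\big(|u|+|\Delta u|\big).
\end{equation}

Let $\Omega\subset M$ be open, and let $\rho\ge0$ be locally Lipschitz on $\Omega$ with $|\nabla\rho|\le1$. The integrated maximum principle \cite[Chapter 12]{Gri09} says that the Dirichlet heat semigroup satisfies $\|e^{\varepsilon\rho}P^\Omega_tf\|_2\le e^{(\varepsilon^2/2-\lambda_0)t}\|e^{\varepsilon\rho}f\|_2$. With $\varepsilon_0=\min\{1,(\lambda_0-\max I)^{1/2}\}$, the Dirichlet Green operator therefore satisfies
\begin{equation}\label{eq:davies}
\|e^{\varepsilon_0\rho}G^\Omega f\|_2\le C\|e^{\varepsilon_0\rho}f\|_2,\qquad\lambda\in I.
\end{equation}

\begin{lem}\label{lem:H}
Let $\lambda\in I$ and $d=d(x,y)$.
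\begin{enumerate}
\item $H(x',y)\le Ce^{Cd(x,x')}H(x,y)$, and the same holds for $g$.
\item $\int_Me^{2\varepsilon_0d(y,w)}H(y,w)^2\,dw\le C/V(y)$.
\item $ce^{-Cd}\le g(x,y)\le Ce^{-cd}$.
\item $\psi_y(x)\le Ce^{-cd^2}H(x,y)$. If $d\ge1$, then $\int_0^1p_t(x,y)\,dt\le Ce^{-cd^2}H(x,y)$, and so $1\le G(x,y)/H(x,y)\le1+Ce^{-cd^2}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), integrate \eqref{eq:harnack} with $s=t+1$, iterate along a geodesic, and use \eqref{eq:vol}. For (ii), apply \eqref{eq:davies} with $\Omega=M$, $\rho=d(y,\cdot)$ and $f=\psi_y$, and bound the right-hand side by \eqref{eq:vol} and \eqref{eq:gauss}. Restricting the integral in (ii) to $B(x,1)$ and using (i) gives the upper bound in (iii). The lower bound follows from $g(y,y)\ge c$ and (i). Finally, (iv) follows from that lower bound, \eqref{eq:vol} and \eqref{eq:gauss}.
\end{proof}

Since $\int_M(G-H)(x,w)\,dw\le C$, it follows that $\int_{B(x,R)}G(x,w)\,dw\le C_R$ for each $R$.

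\subsection{Ancona inequalities and occupation times}\label{sec:ancona}

After enlarging $\delta$ we may assume that $\delta\ge1$ and that, for all points and all geodesics $[x,y]$,
\[
(x|y)_z\ge\min\{(x|w)_z,(w|y)_z\}-\delta,\qquad d(z,[x,y])\le(x|y)_z+\delta
\]
(see \cite[Chapter III.H]{BH99}). We say that $z$ is \emph{between} $x$ and $y$ if $(x|y)_z\le2\delta$.

Let $\gamma$ be a unit speed minimizing geodesic from $x=\gamma(0)$ to $y$, and set
\begin{equation}\label{eq:j}
j(w)=(w|y)_x,\qquad D(w)=d\big(w,\gamma(j(w))\big).
\end{equation}
The function $j$ is $1$-Lipschitz, takes values in $[0,d(x,y)]$, and satisfies $j(\gamma(s))=s$. For $z=\gamma(s)$ we have $(p|x)_z-(p|y)_z=s-j(p)$. The smaller of these two products is at most $\delta$, because $(x|y)_z=0$. This gives the first two of the following facts.
\begin{itemize}
\item If $j(p)\le s$, then $(p|y)_z\le\delta$, so $z$ is between $p$ and $y$.
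\item If $s\le j(w)$, then $(w|x)_z\le\delta$, so $z$ is between $x$ and $w$.
\item If $j(p)\le s\le j(w)$ and $j(w)-j(p)>4\delta$, then $z$ is between $p$ and $w$.
\end{itemize}
For the third, suppose by symmetry that $s-j(p)>2\delta$. Then $(p|x)_z>2\delta$, while $\min\{(w|p)_z,(p|x)_z\}\le(w|x)_z+\delta\le2\delta$. We use these facts without further comment.

The next two propositions are due to Ancona \cite{Anc87,Anc90} in bounded geometry; see also \cite{AS85}. They are proved in the Appendix.

\begin{prop}\label{prop:A1}
If $\lambda\in I$ and $z$ is between $x$ and $y$, then $g(x,y)\asymp g(x,z)g(z,y)$.
\end{prop}

\begin{prop}\label{prop:A2}
If $\lambda\in I$ and $j(w)-j(p)>4\delta$, then
\[
\bigg|\frac{H(p,w)H(x,y)}{H(p,y)H(x,w)}-1\bigg|\le Ce^{-c(j(w)-j(p))}.
\]
\end{prop}

The following lemma bounds the mean time that the process conditioned to go from $x$ to $y$ spends in a slab.

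\begin{lem}\label{lem:occ}
For $\lambda\in I$, $x,y\in M$ and $s\ge0$,
\[
\int_{\{s\le j\le s+1\}}e^{\varepsilon_0D(w)}\,\frac{G(x,w)H(w,y)}{H(x,y)}\,dw\le C.
\]
\end{lem}

\begin{proof}
We may assume $s\le d(x,y)$. The ball $B(x,1)$ contributes at most $C$. Outside it we may replace $G$ by $H$. The point $z=\gamma(j(w))$ is between any two of $x,y,w$, so Proposition \ref{prop:A1} gives
\[
\frac{H(x,w)H(w,y)}{H(x,y)}\asymp\frac{g(z,w)^2}{V(w)}\asymp V(\gamma(s))H(\gamma(s),w)^2 .
\]
Now apply Lemma \ref{lem:H}(ii).
\end{proof}

\section{Gaussian asymptotics of the heat kernel}\label{sec:HK}

For $x\ne y$ and real $\lambda<\lambda_0$ define
\[
m_\lambda(x,y)=\partial_\lambda\log G_\lambda(x,y),\qquad v_\lambda(x,y)=\partial_\lambda^2\log G_\lambda(x,y).
\]
These are the mean and variance of the probability density $e^{\lambda t}p_t(x,y)/G_\lambda(x,y)$ on $(0,\infty)$.

\begin{thm}\label{thm:HK}
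Let Assumption \ref{ass} hold, and let $I\subset(-\infty,\lambda_0)$ be a compact interval. There are positive constants $\varepsilon_1,d_0,C$, depending only on $n,\kappa,\delta,\lambda_0$ and $I$, such that the following hold whenever $\lambda\in I$ and $d=d(x,y)\ge d_0$.
\begin{enumerate}
\item $G_{\lambda+\zeta}(x,y)\ne0$ for all complex $\zeta$ with $|\zeta|<\varepsilon_1$. Both $m_\lambda=m_\lambda(x,y)$ and $v_\lambda=v_\lambda(x,y)$ lie in $[d/C,Cd]$.
\item For every $t>0$,
\[
\bigg|\frac{e^{\lambda t}p_t(x,y)}{G_\lambda(x,y)}-\varphi_{v_\lambda}(t-m_\lambda)\bigg|\le\frac Cd\exp\bigg(-\frac{|t-m_\lambda|}{\sqrt d}\bigg).
\]
In particular the two densities are within $C/\sqrt d$ of each other in $L^1(dt)$.
\item If $t=m_\lambda(x,y)$, then
\[
p_t(x,y)=\frac{e^{-\lambda t}G_\lambda(x,y)}{\sqrt{2\pi v_\lambda(x,y)}}\,(1+\epsilon),\qquad|\epsilon|\le\frac Cd .
\]
\end{enumerate}
\end{thm}

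In (iii), $\lambda$ is the minimizer of $e^{-\lambda t}G_\lambda(x,y)$. Since $\partial_\lambda m_\lambda=v_\lambda\asymp d$, the times covered by (iii) form an interval of length comparable to $d$.

\subsection{A gradient estimate for the Poisson equation}

Fix $\lambda\in I$ and $y\in M$. Put
\[
h=H(\cdot,y),\qquad k=\frac{\psi_y}h,\qquad\mathcal L=\tfrac12\Delta+\nabla\log h\cdot\nabla .
\]
Then $(\frac12\Delta+\lambda)(hF)=h(\mathcal L-k)F$, and $0<k\le Ce^{-cd(\cdot,y)^2}$. For a bounded smooth function $f:M\to\mathbb C$ let
\[
Uf(x)=\frac1{h(x)}\int_MG(x,w)h(w)f(w)\,dw .
\]
As $hf\in L^2$ is smooth, $Uf$ is smooth and $(\mathcal L-k)Uf=-f$. Lemma \ref{lem:occ} gives
\begin{equation}\label{eq:Ugrowth}
|Uf(x)|\le C(1+d(x,y))\|f\|_\infty .
\end{equation}
Define $\|F\|_*=|F(y)|+\sup_M|\nabla F|$.

\begin{prop}\label{prop:grad}
We have $\|Uf\|_*\le C\|f\|_\infty$.
\end{prop}

\begin{proof}
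Let $\|f\|_\infty\le1$ and $d(p,x)\le1$, and define $j$ by \eqref{eq:j}. Then
\[
|Uf(p)-Uf(x)|\le\int_M\bigg|\frac{G(p,w)}{h(p)}-\frac{G(x,w)}{h(x)}\bigg|\,h(w)\,dw .
\]
On $\{j\le4\delta+1\}$ we estimate the two terms separately. There $(w|y)_p\le4\delta+2$, so Lemma \ref{lem:occ}, applied to $(x,y)$ and to $(p,y)$, bounds this part by $C$. On $\{j>4\delta+1\}$ we use $j(p)\le1$. By Proposition \ref{prop:A2} and Lemma \ref{lem:H}(iv), the integrand is at most $Ce^{-cj(w)}G(x,w)h(w)/h(x)$. Summing Lemma \ref{lem:occ} over slabs bounds this part by $C$ as well.

Hence $F=(Uf-Uf(x))h/h(x)$ is bounded by $C$ on $B(x,1)$. So is
\[
(\tfrac12\Delta+\lambda)F=\big(Uf(x)\,k-f\big)h/h(x),
\]
by \eqref{eq:Ugrowth} and the decay of $k$. Since $\nabla F(x)=\nabla Uf(x)$, \eqref{eq:CTT} gives $|\nabla Uf(x)|\le C$. The bound on $Uf(y)$ is contained in \eqref{eq:Ugrowth}.
\end{proof}

\subsection{Estimates of the Green function at complex parameters}

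\begin{prop}\label{prop:zero}
There are $\varepsilon_1,d_0>0$ with the following property. For $\lambda\in I$ and $d(x,y)\ge d_0$ there is a holomorphic function $\Lambda_{x,y}$ on $\{|\zeta|<\varepsilon_1\}$ with $\Lambda_{x,y}(0)=0$ such that
\[
G_{\lambda+\zeta}(x,y)=e^{\Lambda_{x,y}(\zeta)}G_\lambda(x,y),\qquad|\Lambda_{x,y}(\zeta)|\le Cd(x,y).
\]
If also $d(x',y)\ge d_0$, then $|\Lambda_{x,y}-\Lambda_{x',y}|\le C(1+d(x,x'))$.
\end{prop}

\begin{proof}
We look for $F$ such that $(\frac12\Delta+\lambda+\zeta)(he^F)=-\psi_y$. This equation is equivalent to
\begin{equation}\label{eq:riccati}
(\mathcal L-k)F=-\zeta-\mathcal N(F),\qquad\mathcal N(F):=\tfrac12\nabla F\cdot\nabla F+k\,(e^{-F}-1+F),
\end{equation}
where the dot product is complex bilinear. We have $|F|\le\|F\|_*(1+d(\cdot,y))$, and $k$ has Gaussian decay. Therefore
\[
\|\mathcal N(F_1)-\mathcal N(F_2)\|_\infty\le Ca\,\|F_1-F_2\|_*\qquad\text{if }\|F_1\|_*,\|F_2\|_*\le a\le1 .
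\]
Also $\mathcal N(0)=0$. By Proposition \ref{prop:grad} we can choose first $a\in(0,\varepsilon_0]$ and then $\varepsilon_1\in(0,\lambda_0-\max I)$ so that, for $|\zeta|<\varepsilon_1$, the map
\[
F\mapsto U(\zeta+\mathcal N(F))
\]
sends the set of smooth functions with $\|F\|_*\le a$ into itself and contracts distances by a factor $\frac12$. Its iterates from $0$ converge in $\|\cdot\|_*$ to a $C^1$ function $F_\zeta$. This limit solves \eqref{eq:riccati} in the sense of distributions, and so is smooth by elliptic regularity. It depends continuously on $\zeta$, and $F_0=0$.

By Lemma \ref{lem:H}(ii) and $a\le\varepsilon_0$, the function $u=he^{F_\zeta}$ is in $L^2$. By its equation, so is $\Delta u$. As $M$ is complete, $u$ belongs to the domain of the self-adjoint Laplacian. Hence $u=G_{\lambda+\zeta}\psi_y=e^{-\zeta}H_{\lambda+\zeta}(\cdot,y)$, that is,
\[
H_{\lambda+\zeta}(x,y)=e^{\zeta+F_\zeta(x)}H_\lambda(x,y).
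\]
In particular $F_\zeta(x)$ is holomorphic in $\zeta$, and $|H_{\lambda+\zeta}(x,y)|\ge ce^{-d}H_\lambda(x,y)$ with $d=d(x,y)$. Lemma \ref{lem:H}(iv) now shows that $|G_{\lambda+\zeta}/H_{\lambda+\zeta}-1|\le Ce^{d-cd^2}\le\frac12$ for $d\ge d_0$, if $d_0$ is large. So the holomorphic logarithm exists, and $|\Lambda_{x,y}(\zeta)-F_\zeta(x)|\le C$. Both bounds follow from $\|F_\zeta\|_*\le1$.
\end{proof}

By Cauchy's estimates, $m_\lambda,v_\lambda\le Cd(x,y)$ for $d(x,y)\ge d_0$. If also $d(x',y)\ge d_0$, then
\begin{equation}\label{eq:lip}
|m_\lambda(x,y)-m_\lambda(x',y)|+|v_\lambda(x,y)-v_\lambda(x',y)|\le C(1+d(x,x')).
\end{equation}
By symmetry the same holds in the second variable. The next estimate does not use hyperbolicity.

\begin{prop}\label{prop:decay}
For $\lambda\in I$, $\theta\in\mathbb R$ and $d=d(x,y)\ge4$,
\[
|G_{\lambda+i\theta}(x,y)|\le(1+c\theta^2)^{-d/4}G_\lambda(x,y).
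\]
\end{prop}

\begin{proof}
Let $\theta\ne0$, $u=G_{\lambda+i\theta}(\cdot,y)$ and $u_0=G_\lambda(\cdot,y)$. Suppose that $d(x,y)\ge2$ and that $|u|\le Au_0$ on $B(x,1)$. For $A'>A$ put
\[
F(t,\cdot)=A'u_0-{\rm Re}\,(e^{-i\theta t}u).
\]
Then $e^{-\lambda t}F$ is a positive solution of the heat equation on $\mathbb R\times B(x,1)$. By \eqref{eq:LY} there is a constant $C_0>0$ with $\partial_tF(t,x)\ge-C_0F(t,x)$ for all $t$. This reads
\[
{\rm Re}\,\big((C_0-i\theta)e^{-i\theta t}u(x)\big)\le C_0A'u_0(x).
\]
Maximizing over $t$ and letting $A'\downarrow A$, we get $|u(x)|\le(1+\theta^2/C_0^2)^{-1/2}Au_0(x)$.

We start from $|u|\le u_0$. By induction on $N$, we have $|u|\le(1+\theta^2/C_0^2)^{-N/2}u_0$ at all points whose distance from $y$ is at least $N+1$. Take $N=\lfloor d\rfloor-1\ge d/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:HK}}

\begin{proof}[Proof of Theorem \ref{thm:HK}]
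We apply Proposition \ref{prop:decay} on a compact interval in $(-\infty,\lambda_0)$ whose interior contains $I$ and $I-1$. Comparing the terms of order $\theta^2$ at $\theta=0$ gives $v_\lambda\ge cd$ on this interval. Then $m_\lambda\ge\int_{\lambda-1}^\lambda v_\mu\,d\mu\ge cd$ for $\lambda\in I$. Together with Proposition \ref{prop:zero}, this proves (i).

Write $m=m_\lambda$, $v=v_\lambda$ and $\Lambda=\Lambda_{x,y}$. Let $f(t)=e^{\lambda t}p_t(x,y)/G_\lambda(x,y)$, extended by $0$ to $t\le0$. It is a continuous function. By Cauchy's estimates,
\begin{equation}\label{eq:taylor}
\Lambda(\zeta)=m\zeta+\tfrac12v\zeta^2+b\zeta^3+O(d|\zeta|^4),\qquad|b|\le Cd,\quad|\zeta|\le\varepsilon_1/2 .
\end{equation}
Put
\[
\mathcal E(\zeta)=\int_{\mathbb R}e^{\zeta(t-m)}\big(f(t)-\varphi_v(t-m)\big)\,dt=e^{-m\zeta}\frac{G_{\lambda+\zeta}(x,y)}{G_\lambda(x,y)}-e^{v\zeta^2/2}.
\]
Let $a$ be real with $|a|\le d^{-1/2}$, and let $d_0$ be large. Since $v\asymp d$, \eqref{eq:taylor} gives a constant $\theta_0>0$ such that
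\[
|\mathcal E(a+i\theta)|\le Cd\,(d^{-3/2}+|\theta|^3)e^{-cd\theta^2},\qquad|\theta|\le\theta_0 .
\]
Moreover $e^{\Lambda(a)-ma}\le C$. So Proposition \ref{prop:decay}, applied at $\lambda+a$, gives
\begin{equation}\label{eq:tail}
\int_{|\theta|>\theta_0}|\mathcal E(a+i\theta)|\,d\theta\le Ce^{-cd}.
\end{equation}
By Fourier inversion, $e^{a(t-m)}|f(t)-\varphi_v(t-m)|\le C/d$. Taking $a=\pm d^{-1/2}$ proves (ii).

For (iii) take $a=0$. By \eqref{eq:taylor}, for $|\theta|\le\theta_0$,
\[
\mathcal E(i\theta)=-ib\theta^3e^{-v\theta^2/2}+O\big((d\theta^4+d^2\theta^6)e^{-cd\theta^2}\big).
\]
The first term is odd. Using \eqref{eq:tail} we get $f(m)-\varphi_v(0)=\frac1{2\pi}\int\mathcal E(i\theta)\,d\theta=O(d^{-3/2})$, which is (iii).
\end{proof}

\section{Case of general Gromov hyperbolic manifolds}\label{sec:BE}

In this section $I=[-\lambda_0/2,\lambda_0/2]$, and a missing subscript means $\lambda=0$. We write $|w|=d(o,w)$, $G(w)=G(o,w)$, $m(w)=m_0(o,w)$ and $v(w)=v_0(o,w)$.

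Let $\partial M$ be the Gromov boundary. By Proposition \ref{prop:A2} and Lemma \ref{lem:H}(iv), the limit
\[
K_\xi(w)=\lim_{y\to\xi}\frac{H(w,y)}{H(o,y)}=\lim_{y\to\xi}\frac{G(w,y)}{G(o,y)}
\]
exists for each $\xi\in\partial M$, locally uniformly in $w$. The function $K_\xi$ is positive and harmonic, and $|\nabla\log K_\xi|\le C$. Hence $K_\xi(X_t)$ is a martingale of mean $1$. Let $P^\xi$ be the law with density $K_\xi(X_t)$ with respect to $P$ up to time $t$, and let $E^\xi$ be its expectation. Lemma \ref{lem:martin} confirms that $P^\xi$ is the conditional law given $X_\infty=\xi$.

\begin{thm}\label{thm:BE}
Let Assumption \ref{ass} hold. There are constants $d_0$ and $C$, depending only on $n,\kappa,\delta$ and $\lambda_0$, such that the following hold for all $o\in M$ and $t\ge1$.
\begin{enumerate}
\item We have
\[
\int_M\Big|p_t(o,w)-G(w)\,\varphi_{v(w)}\big(t-m(w)\big)\one_{\{|w|\ge d_0\}}\Big|\,dw\le\frac C{\sqrt t}.
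\]
\item For every $\xi\in\partial M$ and every geodesic ray $\gamma$ from $o$ to $\xi$,
\[
\sup_{r\ge d_0}\bigg|P^\xi(|X_t|\le r)-\Phi\bigg(\frac{m(\gamma(r))-t}{\sqrt{v(\gamma(r))}}\bigg)\bigg|\le\frac C{\sqrt t}.
\]
\item For every $\xi\in\partial M$,
\[
\sup_{a\in\mathbb R}\bigg|P^\xi\bigg(\frac{m(X_t)-t}{\sqrt{v(X_t)}}\le a\bigg)-\Phi(a)\bigg|\le\frac C{\sqrt t}.
\]
The same holds with $P$ in place of $P^\xi$.
\end{enumerate}
\end{thm}

\subsection{Estimates of the conditioned process}

\begin{lem}\label{lem:upper}
For $t\ge1$ and $w\ne o$,
\[
p_t(o,w)\le Ce^{C|w|-\lambda_0t/2}G(w)\qquad\text{and}\qquad p_t(o,w)\le Ct^{-1/2}G(w).
\]
\end{lem}

\begin{proof}
By \eqref{eq:harnack}, $p_t(o,w)\le C\int_{t+1}^{t+2}p_s(o,w)\,ds\le Ce^{-\lambda_0t/2}H_{\lambda_0/2}(o,w)$. Lemma \ref{lem:H}(iii) gives $H_{\lambda_0/2}(o,w)\le Ce^{C|w|}G(w)$, and the first bound follows. It implies the second when $|w|\le\max\{ct,d_0\}$ with $c$ small. For the remaining $w$ use Theorem \ref{thm:HK}(i) and (ii).
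\end{proof}

Fix $\xi$ and $\gamma$. Let $j(w)$ be the increasing limit of $(w|\gamma(R))_o$ as $R\to\infty$, and let $D(w)=d(w,\gamma(j(w)))$. Then $0\le|w|-j(w)\le D(w)$. Lemma \ref{lem:occ} with $y=\gamma(R)$ and Fatou's lemma give
\begin{equation}\label{eq:occxi}
\int_{\{s\le j\le s+1\}}e^{\varepsilon_0D(w)}G(w)K_\xi(w)\,dw\le C,\qquad s\ge0 .
\end{equation}
For $r>0$ define
\[
f_r(w)=\frac{H(w,\gamma(r))}{H(o,\gamma(r))K_\xi(w)} .
\]
Its expectation is explicit:
\begin{equation}\label{eq:Ef}
E^\xi[f_r(X_t)]=\frac1{H(o,\gamma(r))}\int_{t+1}^\infty p_s(o,\gamma(r))\,ds .
\end{equation}
On the other hand, $f_r$ is close to an indicator function:
\begin{equation}\label{eq:find}
|f_r(w)-\one_{\{j(w)\le r\}}|\le Ce^{-c|j(w)-r|}.
\end{equation}
For $j(w)<r-4\delta$ this is Proposition \ref{prop:A2} with $x=o$ and $y=\gamma(R)\to\xi$. For $j(w)\ge r-4\delta$, put $z=\gamma(j(w))$. Proposition \ref{prop:A1}, together with Lemma \ref{lem:H}(i) when $|j(w)-r|\le4\delta$, gives for large $R$
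\begin{gather*}
g(w,\gamma(r))\asymp g(w,z)g(z,\gamma(r)),\\
\frac{g(o,\gamma(R))}{g(w,\gamma(R))}\asymp\frac{g(o,z)}{g(w,z)}\asymp\frac{g(o,\gamma(r))g(\gamma(r),z)}{g(w,z)} .
\end{gather*}
Hence $f_r(w)\asymp g(z,\gamma(r))^2$, and \eqref{eq:find} follows from Lemma \ref{lem:H}(iii).

\begin{lem}\label{lem:martin}
We have $P^\xi(X_t\to\xi)=1$ for every $\xi$, and $P=\int P^\xi\,\omega(d\xi)$ for a probability measure $\omega$ on $\partial M$.
\end{lem}

\begin{proof}
Under $P^\xi$, the process $f_r(X_t)$ is a nonnegative supermartingale. By \eqref{eq:Ef} it tends to $0$ almost surely. By \eqref{eq:find}, $f_r\ge\frac12$ on $\{j\le r-C\}$. As $r$ is arbitrary, $j(X_t)\to\infty$, which means that $X_t\to\xi$.

Let $\mu_R$ be the equilibrium measure of the closed ball $\bar B(o,R)$. It is carried by $\{|y|=R\}$, and $\int G(w,y)\,\mu_R(dy)=1$ for $|w|<R$. Let $\omega$ be a limit point, as $R\to\infty$, of the probability measures $G(y)\mu_R(dy)$ on the compact space $M\cup\partial M$. Then $\int K_\xi(w)\,\omega(d\xi)=1$ for all $w$, which proves the second claim.
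\end{proof}

\begin{lem}\label{lem:set}
Let $t\ge1$, $r\ge d_0$ and $L\ge1$. Let $A\subset M$ be a Borel set such that $\one_A(w)=\one_{\{j(w)\le r\}}$ whenever $|j(w)-r|>L(1+D(w))$. Then
\[
\bigg|P^\xi(X_t\in A)-\Phi\bigg(\frac{m(\gamma(r))-t}{\sqrt{v(\gamma(r))}}\bigg)\bigg|\le C_L\big(t^{-1/2}+r^{-1/2}\big).
\]
\end{lem}

\begin{proof}
The hypothesis and \eqref{eq:find} give $|\one_A-f_r|\le Ce^{\varepsilon_0D-c_L|j-r|}$. By Lemma \ref{lem:upper}, the density of $X_t$ under $P^\xi$ is at most $Ct^{-1/2}GK_\xi$. Summing \eqref{eq:occxi} over slabs, we obtain
\[
|P^\xi(X_t\in A)-E^\xi[f_r(X_t)]|\le C_Lt^{-1/2}.
\]
In \eqref{eq:Ef} we now replace $H$ by $G$, then the density $p_s/G$ by its Gaussian approximation, and then $t+1$ by $t$. By Lemma \ref{lem:H}(iv) and Theorem \ref{thm:HK}, each step costs at most $Cr^{-1/2}$.
\end{proof}

\begin{lem}\label{lem:mono}
For $r'\ge r\ge d_0$ we have $m(\gamma(r'))-m(\gamma(r))\ge c(r'-r)-C$.
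\end{lem}

\begin{proof}
Put $z=\gamma(r)$, $z'=\gamma(r')$ and $l=r'-r$. By \eqref{eq:lip} we may assume that $l$ is large. The function
\[
\Psi(\lambda)=\log\frac{G_\lambda(o,z')}{V(z)G_\lambda(o,z)G_\lambda(z,z')}
\]
is bounded by $C$ on $I$, by Proposition \ref{prop:A1}. By \eqref{eq:lip} and Theorem \ref{thm:HK}(i), $|\Psi''|\le Cl$ on $I$. Taylor's formula with step $l^{-1/2}$ gives $|\Psi'(0)|\le C\sqrt l$. Hence $m(z')-m(z)\ge m_0(z,z')-C\sqrt l\ge cl-C\sqrt l$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:BE}}

\begin{proof}[Proof of Theorem \ref{thm:BE}]
We begin with (i). By Lemma \ref{lem:upper}, the ball $\{|w|<d_0\}$ contributes at most $Ce^{-ct}$. Let $\nu$ be the image of $G(w)\one_{\{|w|\ge d_0\}}dw$ under $m$. By Theorem \ref{thm:HK}, the rest of the integral is at most
\begin{equation}\label{eq:nu}
C\int s^{-1}e^{-c|t-s|/\sqrt s}\,\nu(ds).
\end{equation}
The same theorem gives a constant $s_0$ such that $p_s(o,w)\ge cs^{-1/2}G(w)$ whenever $s\ge s_0$, $|w|\ge d_0$ and $s\le m(w)\le s+\sqrt s$. Since $\int p_s(o,w)\,dw\le1$, we get $\nu([s,s+\sqrt s])\le C\sqrt s$ for $s\ge s_0$. Also $\nu$ is carried by $[c,\infty)$, and $\nu([0,s_0])\le C$. Splitting $(0,\infty)$ at the squares of integers, we bound \eqref{eq:nu} by
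\[
C\sum_{N\ge1}N^{-1}e^{-c|\sqrt t-N|}\le Ct^{-1/2}.
\]

For (ii) and (iii) we may assume that $t$ is large. Choose $\varepsilon_2>0$ such that $m(w)\le t/2$ for $d_0\le|w|\le\varepsilon_2t$. The ball $A=\{|w|\le r\}$ satisfies the hypothesis of Lemma \ref{lem:set} with $L=1$. This proves (ii) for $r\ge\varepsilon_2t$. For $d_0\le r\le\varepsilon_2t$ the Gaussian term in (ii) is at most $Ce^{-ct}$. The case $r=\varepsilon_2t$ therefore gives
\begin{equation}\label{eq:slow}
P^\xi(|X_t|\le\varepsilon_2t)\le Ct^{-1/2},
\end{equation}
and (ii) follows for all $r\ge d_0$.

By monotonicity in $a$, it suffices to prove (iii) for $|a|\le t^{1/4}$. On $W=\{|w|\ge\varepsilon_2t\}$ let $q=m-a\sqrt v$. Since $v\ge ct$ on $W$, \eqref{eq:lip} gives
\[
|a|\,\big|\sqrt{v(w)}-\sqrt{v(w')}\big|\le Ct^{-1/4}(1+d(w,w')),\qquad w,w'\in W.
\]
With \eqref{eq:lip} and Lemma \ref{lem:mono} we obtain, for $w,w'\in W$ and $s'\ge s\ge\varepsilon_2t$,
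\begin{equation}\label{eq:q}
|q(w)-q(w')|\le C(1+d(w,w')),\qquad q(\gamma(s'))-q(\gamma(s))\ge c(s'-s)-C .
\end{equation}
The function $q$ is continuous, and $q(\gamma(\varepsilon_2t))\le t/2+Ct^{3/4}<t$. So there is $r\ge\varepsilon_2t$ with $q(\gamma(r))=t$, that is, $(m(\gamma(r))-t)/\sqrt{v(\gamma(r))}=a$.

We claim that $A=(M\setminus W)\cup\{w\in W:q(w)\le t\}$ satisfies the hypothesis of Lemma \ref{lem:set}, with this $r$ and a uniform constant $L$. If $w\notin W$, then $w\in A$ and $j(w)\le r$. If $w\in W$, then $d(w,\gamma(|w|))\le2D(w)$, and so
\[
q(w)-t=q(\gamma(|w|))-q(\gamma(r))+O(1+D(w)).
\]
By \eqref{eq:q}, this has the sign of $j(w)-r$ once $|j(w)-r|>L(1+D(w))$ with $L$ large. The claim follows. Lemma \ref{lem:set} and \eqref{eq:slow} now give (iii) for $P^\xi$. Integrating against $\omega$ gives it for $P$.
\end{proof}

\subsection{Sharpness of Theorem \ref{thm:BE}}\label{sec:sharp}

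On $\mathbb H^3$ we have $G_\lambda(o,w)=e^{-r\sqrt{1-2\lambda}}/(2\pi\sinh r)$ with $r=|w|$, so $m(w)=v(w)=r$. Both (ii) at $r=t$ and (iii) at $a=0$ then concern $|P(R_t\le t)-\frac12|$. This is at least $ct^{-1/2}$ by \cite[Theorem 1.1]{Shi23}. Moreover $p_t/G=r(2\pi t^3)^{-1/2}e^{-(r-t)^2/(2t)}$. For $r=t+u\sqrt t$ with $u$ bounded, its ratio to $\varphi_r(t-r)$ is $1+(3u-u^3)/(2\sqrt t)+O(1/t)$. So the rate in (i) is optimal as well.

Next consider a rotationally symmetric Cartan-Hadamard surface of pinched negative curvature whose radial drift is $b(r)=1+\frac1{10}\sin r$ for large $r$. The image of $G(w)\,dw$ under $|\cdot|$ has density
\[
\pi(r)=2\int_0^\infty\exp\Big(-2\int_r^{r+s}b(u)\,du\Big)ds .
\]
For large $r$ it is periodic, and it is not constant because $\pi'=2b\pi-2$. By (i), the density of $R_t$ is close in $L^1$ to $\pi(r)\varphi_{v(r)}(t-m(r))$. By \eqref{eq:lip}, the second factor is almost constant over a period in the bulk of the distribution. Thus $R_t$ is not asymptotically normal in total variation, and a bound like \eqref{eq:intro4} needs a further hypothesis.

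\section{Case of a compact quotient}\label{sec:cocompact}

Let $M$ be the universal cover of a closed connected manifold $M/\Gamma$ of negative sectional curvature. In this section constants depend on $M/\Gamma$. By Ledrappier's theorem \cite{Led95} (see also \cite[Theorem 1]{Kim20}), there are $\ell,\sigma>0$ such that $(R_t-\ell t)/(\sigma\sqrt t)$ converges in law to a standard normal variable $Z$.

\begin{thm}\label{thm:cocompact}
There is a constant $C$ such that for all $o\in M$ and $t\ge1$,
\[
d_{\rm TV}\bigg(\Law\bigg(\frac{R_t-\ell t}{\sigma\sqrt t}\bigg),\Law(Z)\bigg)\le\frac C{\sqrt t}.
\]
\end{thm}

The example of $\mathbb H^3$ shows that the rate is optimal.

\subsection{Estimates of Busemann functions}

By scaling we may assume that the curvature is at most $-1$. For $x,y\in M$ and $p,q\in M\cup\partial M$ put
\[
\rho_x(p,q)=e^{-(p|q)_x}\le1,\qquad b_p(x,y)=d(x,y)+2\log\rho_x(y,p).
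\]
For $p\in M$ we have $b_p(x,y)=d(y,p)-d(x,p)$, and for $p\in\partial M$ it is the Busemann function. It is an additive cocycle in $(x,y)$, it satisfies $|b_p(x,y)|\le d(x,y)$, and
\begin{equation}\label{eq:conf}
\rho_y(p,q)=\rho_x(p,q)\,e^{-(b_p(x,y)+b_q(x,y))/2}.
\end{equation}
In a CAT$(-1)$ space, $\rho_x$ is continuous and satisfies the triangle inequality on $M\cup\partial M$ \cite{NS16}. Since $\rho_x(y,p)\ge e^{-d(x,y)}$, this gives
\begin{equation}\label{eq:blip}
|b_p(x,y)-b_q(x,y)|\le2e^{d(x,y)}\rho_x(p,q).
\end{equation}
By \eqref{eq:vol} and \eqref{eq:gauss},
\begin{equation}\label{eq:expmom}
\sup_{x\in M}\sup_{s\le1}E_x[e^{ad(x,X_s)}]<\infty,\qquad a>0 .
\end{equation}

For $\xi\in\partial M$, the function $b_\xi(x,\cdot)$ is $C^2$, with gradient of length $1$ and Laplacian at least $n-1\ge1$ \cite{HI77}. So for $\xi,\eta\in\partial M$ the function $u=e^{-(b_\xi(x,\cdot)+b_\eta(x,\cdot))/4}$ satisfies $\frac12\Delta u\le-\frac18u$. Hence $E_x[u(X_t)]\le e^{-t/8}$. By \eqref{eq:conf} and $b_o(o,y)\ge b_\xi(o,y)$, we obtain
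\begin{equation}\label{eq:contract}
E_x\big[\rho_{X_t}(\xi,\eta)^{1/2}\big]\le e^{-t/8}\rho_x(\xi,\eta)^{1/2},\qquad E\big[\rho_{X_t}(o,\xi)^{1/2}\big]\le e^{-t/8}.
\end{equation}
Now split time into intervals of length at most $1$, and use \eqref{eq:blip}, \eqref{eq:expmom}, \eqref{eq:contract} and the Markov property. With $Y_t=R_t-b_\xi(o,X_t)$, this gives for $0\le s\le t$
\begin{equation}\label{eq:diff}
E_x|b_\xi(x,X_t)-b_\eta(x,X_t)|\le C_1\rho_x(\xi,\eta)^{1/2},\qquad E|Y_t-Y_s|\le Ce^{-s/8}.
\end{equation}
As $Y_0=0$, we have in particular $E|Y_t|\le C$.

\subsection{Estimates of characteristic functions}

Following \cite{Led95}, let $\mathcal B$ be the Banach space of continuous $\Gamma$-invariant functions $f$ on $M\times\partial M$ with
\[
[f]=\sup_{x,\ \xi\ne\eta}\frac{|f(x,\xi)-f(x,\eta)|}{\rho_x(\xi,\eta)^{1/2}}<\infty,
\]
normed by $\|f\|_\infty+[f]$. For $z\in\mathbb C$, the operators
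\[
Q_z^tf(x,\xi)=E_x\big[e^{zb_\xi(x,X_t)}f(X_t,\xi)\big]
\]
form a semigroup. By \eqref{eq:conf}--\eqref{eq:expmom}, $z\mapsto Q_z^t$ is an entire family of bounded operators on $\mathcal B$, locally bounded uniformly in $t\le1$. For real $\theta$, \eqref{eq:contract} and \eqref{eq:diff} give
\begin{equation}\label{eq:LYineq}
\|Q_{i\theta}^tf\|_\infty\le\|f\|_\infty,\qquad[Q_{i\theta}^tf]\le e^{-t/8}[f]+C_1|\theta|\,\|f\|_\infty .
\end{equation}

\begin{lem}\label{lem:low}
There is a holomorphic function $\beta(z)=\ell z+\frac12\sigma^2z^2+O(|z|^3)$ near $0$ such that, uniformly in $x,\xi$, $t\ge0$ and small $z$,
\[
Q_z^t1(x,\xi)=e^{t\beta(z)}(1+O(|z|))+O(e^{-ct}).
\]
\end{lem}

\begin{proof}
By \eqref{eq:LYineq}, $Q_0^tf(x,\xi)$ is within $e^{-t/8}[f]$ of its average in $\xi$ for the visual measure at $x$. That average is a function on $M/\Gamma$, where the heat semigroup converges exponentially fast in the uniform norm. So the oscillation of $Q_0^{2t}f$ is at most $Ce^{-ct}(\|f\|_\infty+[f])$. As $Q_0^t$ is Markov, it converges exponentially fast, in the operator norm on $\mathcal B$, to a projection $\Pi_0$ onto the constants.

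Analytic perturbation theory (see \cite{HH01}) gives $Q_z^N=e^{N\beta(z)}\Pi_z+O(e^{-cN})$ for integers $N\ge0$ and small $z$. Here $\beta$ and $\Pi_z$ are holomorphic, $\beta(0)=0$, and $\beta$ is real on the real axis. Apply this with $N=\lfloor t\rfloor$ to $Q_z^{t-N}1=1+O(|z|)$ to obtain the formula. Finally put $z=i\theta/\sqrt t$ and let $t\to\infty$. Since $E|Y_t|\le C$, comparison with Ledrappier's theorem gives $\beta'(0)=\ell$ and $\beta''(0)=\sigma^2$.
\end{proof}

\begin{prop}\label{prop:dolg}
For every $\theta_1>0$ there is $A>0$ such that
\[
\|Q_{i\theta}^t1\|_\infty\le3\exp\big(-t(2+|\theta|)^{-A}\big),\qquad t\ge0,\quad\theta\in\mathbb R,\quad|\theta|\ge\theta_1 .
\]
\end{prop}

\begin{proof}
Let $\|f\|_\theta=\max\{\|f\|_\infty,[f]/(2C_1|\theta|)\}$ and $R=A_1\log(2+|\theta|)$, where $A_1$ is a large constant. It suffices to prove that $\|Q_{i\theta}^Rf\|_\theta\le1-e^{-CR}$ whenever $\|f\|_\theta\le1$. Indeed, we can then iterate $\lfloor t/R\rfloor$ times and use the first bound in \eqref{eq:LYineq}. The second bound in \eqref{eq:LYineq} gives $[Q_{i\theta}^Rf]\le\frac32C_1|\theta|$, so only the uniform norm has to be estimated.

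Fix $(x,\xi)$, and multiply $f$ by a constant of modulus $1$ so that $Q_{i\theta}^Rf(x,\xi)\ge0$. Put $u(y)=e^{i\theta b_\xi(x,y)}f(y,\xi)$. Since $|u|\le1$, \eqref{eq:gauss} gives
\[
2\big(1-Q_{i\theta}^Rf(x,\xi)\big)\ge\int_Mp_R(x,y)|1-u(y)|^2\,dy\ge e^{-CR}\int_{B(x,2R)}|1-u(y)|^2\,dy .
\]
We show that every $\Gamma$-orbit contains a point of $B(x,2R)$ at which $|1-u|\ge\frac1{10}$. The last integral is then at least ${\rm vol}(M/\Gamma)/100$, which finishes the proof.

Let $y$ be a point of the orbit within ${\rm diam}(M/\Gamma)$ of $x$. The group $\Gamma$ has no global fixed point in $\partial M$, and $(M\times\partial M)/\Gamma$ is compact. So there is $\tau\in\Gamma$ with $d(y,\tau y)\le C$ such that $\eta=\tau\xi$ satisfies $\rho_y(\xi,\eta)\ge c$. The function
\[
T(p)=b_\xi(y,p)-b_\eta(y,p)=2\log\frac{\rho_y(p,\xi)}{\rho_y(p,\eta)}
\]
extends continuously to $\partial M\setminus\{\xi,\eta\}$. Along an arc from $\xi$ to $\eta$ in the sphere $\partial M$ it takes every real value. Choose $\zeta_0,\zeta_1\in\partial M$ with $T(\zeta_k)=k\pi/\theta$ for $k=0,1$. As $|T(\zeta_k)|\le\pi/\theta_1$, the triangle inequality shows that both $\rho_y(\zeta_k,\xi)$ and $\rho_y(\zeta_k,\eta)$ are at least $c$.

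Choose $p_k\in\Gamma y$ within ${\rm diam}(M/\Gamma)$ of the point at distance $R$ from $y$ on the ray towards $\zeta_k$. Then $\rho_y(p_k,\zeta_k)\le Ce^{-R}$. Therefore $\rho_y(p_k,\xi)$ and $\rho_y(p_k,\eta)$ are at least $c$, and $|T(p_k)-k\pi/\theta|\le Ce^{-R}$. It also follows that $b_\xi(y,p_k)$ and $b_\eta(y,p_k)$ are at least $R-C$. By \eqref{eq:conf}, $\rho_{p_k}(\xi,\eta)\le Ce^{-R}$, and so
\[
|f(p_k,\xi)-f(p_k,\eta)|\le C|\theta|e^{-R/2}.
\]
By $\Gamma$-invariance, $u(\tau^{-1}p)=e^{i\theta b_\eta(\tau x,p)}f(p,\eta)$. With $\alpha=e^{i\theta(b_\xi(x,y)-b_\eta(\tau x,y))}$ we conclude that
\[
\big|u(p_k)-(-1)^k\alpha\,u(\tau^{-1}p_k)\big|\le C|\theta|e^{-R/2}\le\tfrac1{10},\qquad k=0,1,
\]
if $A_1$ is large. The four points $p_k,\tau^{-1}p_k$ lie in $\Gamma y\cap B(x,2R)$. If $|1-u|<\frac1{10}$ at all four, then both $|1-\alpha|$ and $|1+\alpha|$ are at most $\frac3{10}$, which is impossible.
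\end{proof}

Very high frequencies are handled by the following lemma.

\begin{lem}\label{lem:smooth}
For $t\ge2$, $\Law(R_t)$ is the sum of a measure of mass at most $Ce^{-ct}$ and a measure with a smooth density $F_t$ on $\mathbb R$ such that $\|F_t^{(k)}\|_{L^1}\le C_k$ for every $k\ge0$.
\end{lem}

\begin{proof}
Let $\chi:\mathbb R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Write the volume element in polar coordinates at $o$ as $J(r,e)\,dr\,de$, and put
\[
F_t(r)=\chi(r)\int p_t(o,\exp_o(re))\,J(r,e)\,de .
\]
The remaining mass is at most $P(R_t\le2)\le Ce^{-ct}$, by Lemma \ref{lem:upper}.

The function $\partial_r\log J$ is the trace of the shape operator $S$ of the sphere, which is bounded for $r\ge1$. In a parallel frame along the ray, $S'=-S^2-\mathcal R$, where $\mathcal R$ is the Jacobi curvature operator. All derivatives of $\mathcal R$ are bounded, because $M/\Gamma$ is compact. By induction, $|\partial_r^kJ|\le C_kJ$ for $r\ge1$. Interior parabolic estimates and \eqref{eq:harnack} give $|\nabla^kp_t(o,\cdot)|\le C_kp_{t+1}(o,\cdot)$ for $t\ge2$. The Leibniz rule now gives the claim.
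\end{proof}

\subsection{Proof of Theorem \ref{thm:cocompact}}

\begin{proof}[Proof of Theorem \ref{thm:cocompact}]
We may assume that $t$ is large. Write $\|\cdot\|$ for the total variation norm of a signed measure, and $\mu_s$ for the normal law with mean $\ell s$ and variance $\sigma^2s$. Let $s\in\{t/2,t\}$ and
\[
\phi(\theta)=E_x\big[e^{i\theta(b_\xi(x,X_s)-\ell s)}\big].
\]
By Lemma \ref{lem:low} there is $\theta_1>0$ such that, for complex $\theta$ with $|\theta|\le3\theta_1$ and $|{\rm Im}\,\theta|\le t^{-1/2}$,
\begin{equation}\label{eq:low}
\big|\phi(\theta)-e^{-\sigma^2s\theta^2/2}\big|\le C(|\theta|+t|\theta|^3)e^{-ct|\theta|^2}+Ce^{-ct}\le Ct^{-1/2}e^{-c't|\theta|^2}.
\end{equation}
By Cauchy's estimate, the derivative of this difference is at most $Ce^{-ct\theta^2}$ for real $\theta$ with $|\theta|\le2\theta_1$.

Take $A$ from Proposition \ref{prop:dolg}, and put $\Theta=t^{1/(2A)}$. Then $|\phi(\theta)|\le Ce^{-c\sqrt t}$ for $\theta_1\le|\theta|\le3\Theta$. Since $|\phi''|\le Ct^2$, Taylor's formula gives a bound of the same form for $\phi'$ on $2\theta_1\le|\theta|\le2\Theta$.

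Let $\varrho$ be a real Schwartz function whose Fourier transform is $1$ on $[-1,1]$ and $0$ outside $[-2,2]$. Put $\varrho_t(r)=\Theta\varrho(\Theta r)$. Let $F$ be the density of $\Law_{P_x}(b_\xi(x,X_s))*\varrho_t-\mu_s$, translated by $-\ell s$. The estimates above show that $\|\hat F\|_2\le Ct^{-3/4}$ and $\|\hat F'\|_2\le Ct^{-1/4}$. By the Cauchy-Schwarz inequality and Plancherel's theorem,
\[
\|F\|_{L^1}^2\le\int\frac{dr}{t+r^2}\int(t+r^2)F(r)^2\,dr\le\frac Ct .
\]
Thus, uniformly in $x$ and $\xi$,
\begin{equation}\label{eq:bus}
\big\|\Law_{P_x}(b_\xi(x,X_s))*\varrho_t-\mu_s\big\|\le Ct^{-1/2},\qquad s\in\{t/2,t\}.
\end{equation}

It remains to pass from the Busemann function to the distance. Fix $\xi$ and put $S_t=b_\xi(o,X_t)$, so that $R_t=S_t+Y_t$. The function $\varrho$ has integral $1$, and all its moments of positive order vanish. Lemma \ref{lem:smooth} and Taylor's formula, with an integer $k\ge A$, give
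\[
\|\Law(R_t)-\Law(R_t)*\varrho_t\|\le Ce^{-ct}+C_k\Theta^{-k}\le Ct^{-1/2}.
\]
By \eqref{eq:diff},
\[
\big\|\big(\Law(R_t)-\Law(S_t+Y_{t/2})\big)*\varrho_t\big\|\le\|\varrho_t'\|_{L^1}\,E|Y_t-Y_{t/2}|\le C\Theta e^{-t/16}.
\]
Next apply the Markov property at time $t/2$ and \eqref{eq:bus}. The measures $\Law(S_t+Y_{t/2})*\varrho_t$ and $\Law(S_t)*\varrho_t$ are within $Ct^{-1/2}$ of
\[
\Law(S_{t/2}+Y_{t/2})*\mu_{t/2}\qquad\text{and}\qquad\Law(S_{t/2})*\mu_{t/2},
\]
respectively. These two differ by at most $Ct^{-1/2}E|Y_{t/2}|\le Ct^{-1/2}$. Finally, $\|\Law(S_t)*\varrho_t-\mu_t\|\le Ct^{-1/2}$ by \eqref{eq:bus}. Adding up, we obtain $\|\Law(R_t)-\mu_t\|\le Ct^{-1/2}$.
\end{proof}

\appendix
\section{Appendix}

We prove the two inequalities stated in Section \ref{sec:ancona}. The first proof follows the scheme of Gou\"ezel and Lalley \cite{GL13,Gou14}. The second is an oscillation argument of the kind used in \cite{AS85,Anc87}.

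Fix $\lambda\in I$. Expectations that involve a hitting time are restricted to the event that it is finite. If $T$ is the hitting time of a closed ball $B$ and $\Omega=M\setminus B$, the strong Markov property gives
\begin{equation}\label{eq:hunt}
G(x,y)=G^\Omega(x,y)+E_x[e^{\lambda T}G(X_T,y)].
\end{equation}
Let $T_z$ be the hitting time of $\bar B(z,1)$. By Lemma \ref{lem:H}, $G(\cdot,z)\asymp1/V(z)$ on the boundary of this ball. So \eqref{eq:hunt} with $y=z$ gives
\begin{equation}\label{eq:hit}
E_x[e^{\lambda T_z}]\asymp V(z)H(x,z).
\end{equation}
For $x\in\bar B(z,1)$ this is clear directly.

\begin{proof}[Proof of Proposition \ref{prop:A1}]
By \eqref{eq:hit} and Lemma \ref{lem:H}(i),
\[
H(x,y)\ge E_x[e^{\lambda T_z}H(X_{T_z},y)]\ge cV(z)H(x,z)H(z,y).
\]
This is the lower bound.

For the upper bound, Lemma \ref{lem:H} allows us to assume that $z=\gamma(0)$ lies on a minimizing geodesic from $x=\gamma(-s_0)$ to $y=\gamma(t_0)$, with $s_0,t_0\ge2$. For $2\le s\le s_0$ and $2\le t\le t_0$ put
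\[
A(s,t)=\sup\bigg\{\frac{G(x',y')}{V(z)G(x',z)G(z,y')}:\ x'\in\bar B\big(\gamma(-s),\tfrac s{10}\big),\ y'\in\bar B\big(\gamma(t),\tfrac t{10}\big)\bigg\}.
\]
The points $x',y',z$ are at mutual distances at least $1$, so it suffices to bound $A(s_0,t_0)$.

Suppose that $s\ge t$ and $s\ge s_*$, where $s_*$ is a large constant. Apply \eqref{eq:hunt} to $G(x',y')$ with $B=\bar B(\gamma(-s/2),s/20)$. The second term is at most
\[
A(s/2,t)V(z)G(z,y')\,E_{x'}[e^{\lambda T}G(X_T,z)]\le A(s/2,t)V(z)G(x',z)G(z,y').
\]
To bound the first term, consider a geodesic quadrilateral with vertices $\gamma(-s),x',y',\gamma(t)$. Its two short sides are at distance at least $2s/5$ from $\gamma(-s/2)$. So this point is within $2\delta$ of $[x',y']$. A path from $x'$ to $y'$ in $\Omega$ therefore avoids a ball of radius $s/20-2\delta$ centered on $[x',y']$. By \cite[Proposition III.H.1.6]{BH99}, its length is at least $e^{cs}$.

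Apply \eqref{eq:davies} with $f=\one_{B(y',1)}$ and $\rho=\min\{d_\Omega(y',\cdot),e^{cs}\}$, where $d_\Omega$ is the path distance in $\Omega$. With the elliptic Harnack inequality in both variables, this gives
\[
\sqrt{V(x')V(y')}\,G^\Omega(x',y')\le C\exp(-\varepsilon_0e^{cs}).
\]
Since $g(x',z)g(z,y')\ge ce^{-Cs}$, we obtain $A(s,t)\le A(s/2,t)+C/s$. By symmetry, $A(s,t)\le A(s,t/2)+C/t$ if $t\ge\max\{s,s_*\}$.

Starting from $(s_0,t_0)$, halve the larger variable until both are below $s_*$. The errors are bounded by two convergent geometric series, and the final value of $A$ is bounded by Lemma \ref{lem:H}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:A2}]
The point $\gamma(j(w))$ is between the two points of each of the pairs $(p,w)$, $(x,y)$, $(p,y)$ and $(x,w)$. By Proposition \ref{prop:A1}, the cross ratio in the statement is bounded by $C$. The distance within each pair is at least $j(w)-j(p)$, so by Lemma \ref{lem:H}(iv) we may replace $H$ by $G$. Let
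\[
u=\frac{G(\cdot,w)G(x,y)}{G(\cdot,y)G(x,w)},\qquad\Omega_s=\{j<s\}.
\]
Then $u(x)=1$, and $0\le u\le C$ on $\Omega_{j(w)-5\delta}$. It suffices to find a constant $L$ such that
\begin{equation}\label{eq:osc}
\operatorname*{osc}_{\Omega_{s-L}}u\le(1-c)\operatorname*{osc}_{\Omega_s}u,\qquad L<s\le j(w)-5\delta,
\end{equation}
since the proposition then follows by iteration.

Let $L>4\delta$, $z=\gamma(s-L)$ and $z'=\gamma(s)$. For $j(p)\le s$, \eqref{eq:hit} gives
\[
Q(p):=\frac{E_p[e^{\lambda T_z}G(X_{T_z},y)]}{G(p,y)}\asymp\frac{g(p,z)g(z,y)}{g(p,y)} .
\]
By Proposition \ref{prop:A1}, $Q\ge c_1$ on $\Omega_{s-L}$, with $c_1>0$ independent of $L$. If $j(p)=s$, then $z'$ is between any two of $p,z,y$, and so $Q(p)\asymp g(z,z')^2\le Ce^{-cL}$. Fix $L$ so large that $Q\le c_1/2$ on $\{j=s\}$.

Let $S$ be the exit time from $\Omega_s$. We have $E_p[e^{\lambda S}G(X_S,y)]\le G(p,y)$, so the strong Markov property at $S$ gives
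\[
E_p\big[e^{\lambda T_z}G(X_{T_z},y);\,T_z<S\big]\ge\tfrac12c_1G(p,y),\qquad p\in\Omega_{s-L}.
\]
Let $f$ be either $u-\inf_{\Omega_s}u$ or $\sup_{\Omega_s}u-u$. Then $F=fG(\cdot,y)$ is a nonnegative solution of $(\frac12\Delta+\lambda)F=0$ in $\Omega_s$. Optional stopping and the Harnack inequality near $z$ give
\[
F(p)\ge E_p\big[e^{\lambda T_z}F(X_{T_z});\,T_z<S\big]\ge cf(z)G(p,y),\qquad p\in\Omega_{s-L}.
\]
Thus $\inf_{\Omega_{s-L}}f\ge cf(z)$. Adding this inequality for the two choices of $f$ yields \eqref{eq:osc}.
\end{proof}

\end{document}
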